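\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\one}{\mathbf{1}}

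\title{Linear-size spectral sparsification in $m\,\mathrm{poly}(\log\log n)$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every weighted graph with $n$ vertices and $m$ edges has a $(1\pm\varepsilon)$ spectral sparsifier with $O(n/\varepsilon^{2})$ edges. On sparse graphs, the known constructions exceed linear time by a power of $\log n$, even for fixed $\varepsilon$. We give a randomized construction with expected running time $m(\varepsilon^{-1}\log\log n)^{O(1)}$ on a word RAM. It controls the deviation from the Laplacian only relative to a smoother, and only through moments of low order. A two-grid splitting then turns this into a bound relative to the Laplacian. As a consequence, for every nonsingular symmetric diagonally dominant M-matrix, a multigrid V-cycle with linear cost and bounded condition number can be set up in expected time $m(\log\log n)^{O(1)}$. This answers a question posed at a recent Simons workshop.
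\end{abstract}

\section{Introduction}

Spectral sparsification replaces a graph by a much sparser one with nearly the same energy form~\cite{ST11}. It underlies many fast graph algorithms. The same task arises in algebraic multigrid, where the coarse-grid matrices fill in and have to be thinned out again~\cite{FS14}.

Consider a connected simple graph with $n\geq16$ vertices, $m$ edges, and weights $w_{e}>0$. Its Laplacian is
\begin{displaymath}
A=\sum_{e}w_{e}\bb_{e}\bb_{e}^{T},\qquad \bb_{e}=\one_{u}-\one_{v}\quad\text{for }e=uv.
\end{displaymath}
An \textit{$\varepsilon$-sparsifier} is a reweighted subgraph whose Laplacian $B$ satisfies
\begin{equation}\label{spars}
-\varepsilon A\preceq B-A\preceq\varepsilon A.
\end{equation}
One way to obtain it, due to Reis and Rothvoss~\cite{RR20}, is Algorithm~\ref{alg:outer}. There and below,
\begin{displaymath}
A(\bx):=\sum_{e}x_{e}w_{e}\bb_{e}\bb_{e}^{T}.
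\end{displaymath}

\begin{algorithm}[!htbp]
\caption{Sparsification by partial signings.}\label{alg:outer}
\begin{algorithmic}[1]
\State Signing: find $\bx\in[-1,1]^{m}$ such that $A(\bx)$ is small relative to $A$ and a fixed fraction of the entries of $\bx$ equal $-1$
\State Reweighting: $w_{e}\gets(1+x_{e})w_{e}$, and delete the edges of weight zero
\State Repeat until $O(n/\varepsilon^{2})$ edges remain
\end{algorithmic}
\end{algorithm}

Independent sampling gives sparsifiers with $O(\varepsilon^{-2}n\log n)$ edges~\cite{SS11}. Batson, Spielman, and Srivastava~\cite{BSS12} obtained the optimal order $O(n/\varepsilon^{2})$ in polynomial time. The running time was then reduced to almost quadratic~\cite{ALO15}, to almost linear~\cite{LS15}, and to $m(\varepsilon^{-1}\log n)^{O(1)}$~\cite{LS17}. Jambulapati, Reis, and Tian~\cite{JRT24} removed the polynomial dependence on $\varepsilon^{-1}$; see~\cite{LWZ25,Vaughn26} for further constructions. Dense graphs can be handled in linear time by a preliminary reduction~\cite{KLP15}. For sparse graphs, all bounds known to us contain a power of $\log n$.

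Laplacian systems, in contrast, can be solved to constant accuracy in expected time $m(\log\log n)^{O(1)}$~\cite{JS21}. That solver avoids~\eqref{spars}: it draws new preconditioners as it runs, and each is good only on average. Its authors point to the cost of linear-size sparsification as what holds back the alternative approach through a fixed preconditioner. Problem~2.3 of~\cite{Simons26} asks for a fixed algebraic multigrid preconditioner with linear cost and bounded condition number. Its second variant asks for a setup time of $m(\log\log m)^{O(1)}$, or even $O(m)$.

In this paper, we compute an $\varepsilon$-sparsifier with $O(n/\varepsilon^{2})$ edges in expected time $m(\varepsilon^{-1}\log\log n)^{O(1)}$ (Theorem~\ref{thm:main}), and we deduce the first of these two setup bounds (Theorem~\ref{thm:MG}).

Our first ingredient is related to an idea of Xu and Zhang~\cite{XZ22}. In their analysis of inexact two-grid methods, the deviation of a sparsified coarse-grid matrix from the Galerkin matrix is measured by the restricted smoother, not by the Galerkin matrix itself. In a similar spirit, our algorithm controls $A(\bx)$ only relative to a well-conditioned smoother $M$, so it never solves a Laplacian system. A weak approximation property then yields~\eqref{spars}, because the coarse component is spread so thinly over the edges that random signs average out on it. Error bounds relative to the diagonal have also been studied for their own sake, as additive sparsifiers~\cite{BST19}. Our second ingredient is a signing procedure that inspects only moments of order $(\log\log n)^{O(1)}$ and nevertheless bounds the spectral norm with no logarithmic loss.

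Section~\ref{sec:pre} fixes the computational model and collects the tools. The signing procedure is analyzed in Section~\ref{sec:sign} and applied to graphs in Section~\ref{sec:graph}. Section~\ref{sec:MG} treats multigrid methods, and Section~\ref{sec:con} states what remains open.

\section{Preliminaries}\label{sec:pre}

We work on a RAM with words of $\Theta(\log n)$ bits and access to random words. Weights are floating-point numbers whose exponents fit into a word. The following conventions are used.

\begin{itemize}
\item[--] $\|\cdot\|$ is the Euclidean or spectral norm, $\|\bv\|_{A}^{2}=\bv^{T}A\bv$, and $A^{+}$ is the pseudoinverse.
\item[--] $\tau$ is a power of $4$ with $1/n\leq\tau\leq\tau_{0}$, where $\tau_{0}$ is a sufficiently small constant.
\item[--] $\ell$ is the least power of $2$ with $\ell\geq\max\{1/\tau,\log_{2}\log_{2}n\}$. Thus $\ell$ is large and $\log_{2}n\leq2^{\ell}$. A quantity is \textit{moderate} if it is at most $\ell^{O(1)}$.
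\item[--] An event holds \textit{w.h.p.} if it fails with probability at most $n^{-c}$, where the constant $c$ can be prescribed. Other constants may depend on $c$. All dimensions are $n^{O(1)}$, and we intersect $n^{O(1)}$ such events without comment.
\item[--] A family of vectors $(\ba_{e})$ is \textit{subisotropic} if $\sum_{e}\ba_{e}\ba_{e}^{T}\preceq I$.
\end{itemize}

We need two published results. The first is~\cite[Theorem~1.5]{Tropp12}.

\begin{theorem}\label{thm:Tropp}
Let $Z_{e}$ be fixed $d_{1}\times d_{2}$ matrices and $s_{e}$ independent uniform signs. If $\|\sum Z_{e}Z_{e}^{T}\|$ and $\|\sum Z_{e}^{T}Z_{e}\|$ are at most $\varsigma^{2}$, then
\begin{displaymath}
\Pr\Big(\Big\|\sum s_{e}Z_{e}\Big\|\geq t\Big)\leq(d_{1}+d_{2})\exp\big(-t^{2}/(2\varsigma^{2})\big).
\end{displaymath}
\end{theorem}

The second is the expander decomposition of Saranurak and Wang~\cite{SW19}, combined with Cheeger's inequality. Parallel edges can be accommodated by subdividing them.

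\begin{theorem}\label{thm:SW}
Given an unweighted multigraph with $\mu\geq2$ edges and $\phi\in(0,1)$, a randomized algorithm deletes $O(\phi\mu\log^{3}\mu)$ edges in time $O(\phi^{-1}\mu\log^{4}\mu)$, so that every nonzero Laplacian eigenvalue of the remaining graph is at least $\phi^{2}/2$. It fails with probability at most $\mu^{-c}$, for any prescribed constant $c$.
\end{theorem}

Our algorithm estimates row norms from $O(\log n)$ random vectors, as in~\cite{SS11}. The numbers involved are short, so all these vectors can be processed together. A \textit{circuit of size $\mu$} for a matrix $Z$ is a list of $\mu$ inputs, additions, and multiplications by constants that computes $Z\bxi$. We require the constants, and all intermediate results for inputs in $\{-1,0,1\}$, to be binary fixed-point numbers of moderate length.

\begin{lemma}\label{lem:test}
Let $Z$ have a circuit of size $\mu$, and let the thresholds $\theta_{i}>0$ have rational squares of moderate length. In time $\mu\ell^{O(1)}$, each of the following can be done w.h.p.

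{\rm(i)} Estimate $\Pr(|(Z\bxi)_{i}|>\theta_{i})$ to within $1/20$ for all $i$. Here the entries of $\bxi$ are independent, and are either uniform signs or Bernoulli variables with mean $2^{-\ell^{2}}$.

{\rm(ii)} {\rm(Norm test.)} Accept every row $i$ of $Z$ whose norm is at most $\theta_{i}$, and reject every row $i$ whose norm exceeds $8\theta_{i}$.
\end{lemma}

\begin{proof}
For (i), $k=O(\log n)$ independent samples suffice by Hoeffding's inequality. Scale each variable of the circuit to an integer, and store its $k$ values $z_{j}$ as the single integer $\sum_{j}z_{j}2^{bj}$. A moderate field width $b$ holds each $z_{j}$, and also $k$, with bits to spare. This integer occupies moderately many words, so each instruction takes moderate time.

The inputs are obtained by masking random words; in the Bernoulli case we take the conjunction of $\ell^{2}$ of them. To compare all fields with a threshold, add a suitable multiple of $\sum_{j}2^{bj}$ and extract the leading bit of each field. A multiplication by $\sum_{j}2^{bj}$ then adds up these bits.

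For (ii), let $\bz^{T}$ be a row and use signs. If $\|\bz\|\leq\theta$, then $\Pr(|\bz^{T}\bxi|>4\theta)\leq1/16$. If $\|\bz\|>8\theta$, this probability is at least $3/16$, by the Paley--Zygmund inequality and $\E(\bz^{T}\bxi)^{4}\leq3\|\bz\|^{4}$. We accept when the estimate is at most $1/8$.
\end{proof}

\section{Partial signings from moments of low order}\label{sec:sign}

This section concerns arbitrary vectors. We start with a situation in which a random series has no logarithmic factor in its leading term; a general theory of this phenomenon is given in~\cite{BBH23}. Let $\Lambda$ be a sufficiently large constant multiple of $\log n$. For subisotropic families $(\ba_{e})$ and $(\bc_{e})$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{trivial}
\Big\|\sum x_{e}\ba_{e}\bc_{e}^{T}\Big\|\leq\max_{e}|x_{e}|.
\end{equation}

\begin{lemma}\label{lem:series}
Let $(\ba_{e})$ and $(\bc_{e})$ be subisotropic, with $\|\ba_{e}\|\leq\alpha$ and $\|\bc_{e}\|\leq\delta$. Let $Y=\sum s_{e}\ba_{e}\bc_{e}^{T}$ with independent uniform signs, and fix $\bz$ with $\|\bz\|\leq1$. Then, w.h.p.,
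\begin{subequations}
\begin{align}
\|Y\|&\leq\sqrt{\Lambda}\max\{\alpha,\delta\},\label{ser1}\\
\|Y^{T}\bz\|&\leq\sqrt{\Lambda}\,\delta,\label{ser2}\\
\|Y\|^{2}&\leq\alpha^{2}+4\Lambda\delta.\label{ser3}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
Theorem~\ref{thm:Tropp} applies to $Y$ with $\varsigma=\max\{\alpha,\delta\}$, and to $Y^{T}\bz=\sum s_{e}(\ba_{e}^{T}\bz)\bc_{e}$ with $\varsigma=\delta$. This gives~\eqref{ser1} and~\eqref{ser2}.

Label the indices by distinct nonzero vectors over $\mathbb{F}_{2}$ of length $O(\log n)$. Each linear functional defines the set $J$ of indices on which it equals $1$. For $e\neq f$, exactly a quarter of the functionals give $e\in J$ and $f\notin J$. Writing $Y_{J}$ for the partial sum over $J$, we obtain
\begin{displaymath}
Y^{T}Y=\sum_{e}\|\ba_{e}\|^{2}\bc_{e}\bc_{e}^{T}+4\operatorname*{avg}_{J}\,\sum_{f\notin J}s_{f}\big(Y_{J}^{T}\ba_{f}\big)\bc_{f}^{T}.
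\end{displaymath}
The first sum has norm at most $\alpha^{2}$. The family $(Y_{J}^{T}\ba_{f})_{f}$ is subisotropic by~\eqref{trivial}, and its members have norm at most $\sqrt{\Lambda}\,\delta$ by~\eqref{ser2}. Conditioning on the signs in $J$ and using~\eqref{ser1}, we bound the inner sum by $\Lambda\delta$ for every $J$.
\end{proof}

Let $(\ba_{e})_{e\in E}$ be a subisotropic family in $\R^{N}$. Let $\sigma\in[\ell^{-1/2},1]$ be a power of $2$ with $N\leq\sigma^{2}|E|$. Define
\begin{displaymath}
q:=\ell^{2},\quad\eta:=\ell^{-8},\quad T:=8\eta^{-2},\quad\rho_{t}:=2^{9}\sigma(1+\eta^{2})^{t},\quad\delta:=2^{-\ell^{2}/8}.
\end{displaymath}
Then $\rho:=\rho_{T}=O(\sigma)$, and $\Lambda\delta$ is smaller than any fixed power of $1/\ell$.

Algorithm~\ref{alg:walk} is a random walk in the cube, in the tradition of~\cite{Bansal10,LM15}. As in~\cite{LS15,LWZ25}, an index is treated with caution when its vector is aligned with the extreme eigenvectors of the current sum. Here this alignment is detected by moments of order at most $2q$.

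\begin{algorithm}[!htbp]
\caption{Partial signing.}\label{alg:walk}
\begin{algorithmic}[1]
\State $\bx\gets\mathbf{0}$
\For{$t=0,\ldots,T-1$}
\State Let $X_{t}=\sum_{e}x_{e}\ba_{e}\ba_{e}^{T}$ \Comment{$X_{t}$ is never formed}
\State Apply the norm test to $\ba_{e}^{T}X_{t}^{j}$ with threshold $4\sigma\rho_{t}^{j}/(j+1)$, for $e\in E$ and $0\leq j\leq q$
\State Call $e$ \textit{active} if $|x_{e}|<1$ and its $q+1$ rows are all accepted
\State For each active $e$, set $x_{e}\gets x_{e}+\eta s_{e}$ with a fresh uniform sign $s_{e}$
\EndFor
\State Return whichever of $\bx$ and $-\bx$ has more entries equal to $-1$
\end{algorithmic}
\end{algorithm}

In the analysis we correct every test outcome that violates Lemma~\ref{lem:test}(ii). The corrected process agrees with the actual one w.h.p. Its active indices always satisfy
\begin{equation}\label{active}
\|X_{t}^{j}\ba_{e}\|\leq\frac{32\sigma\rho_{t}^{j}}{j+1}\qquad(0\leq j\leq q).
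\end{equation}

\begin{lemma}\label{lem:moments}
For the corrected process,
\begin{equation}\label{moments}
\E\tr X_{t}^{2k}\leq\Phi_{t,k}:=\frac{N\rho_{t}^{2k}}{(k+1)^{4}}\qquad(0\leq t\leq T,\ 0\leq k\leq q).
\end{equation}
\end{lemma}

\begin{proof}
The cases $t=0$ and $k=0$ are clear. Assume~\eqref{moments} at time $t$ and let $k\geq1$. Write $X=X_{t}$ and $\Delta=X_{t+1}-X_{t}$, so that $\|\Delta\|\leq\eta$. Expand $\tr(X+\Delta)^{2k}$ and average over the new signs. Terms of odd degree in $\Delta$ vanish. The terms of degree two give
\begin{equation}\label{second}
k\eta^{2}\sum_{e\text{ active}}\ \sum_{i=0}^{2k-2}\big(\ba_{e}^{T}X^{i}\ba_{e}\big)\big(\ba_{e}^{T}X^{2k-2-i}\ba_{e}\big).
\end{equation}

Put $\mu_{j}=\|X^{j}\ba_{e}\|^{2}$. Since $|\ba_{e}^{T}X^{2j+1}\ba_{e}|\leq\sqrt{\mu_{j}\mu_{j+1}}$, a term with odd $i$ is at most the mean of its two neighbors. Hence the inner sum is at most $4\sum_{j\leq(k-1)/2}\mu_{j}\mu_{k-1-j}$. We bound $\mu_{j}$ by~\eqref{active}, and the sum of $\mu_{k-1-j}$ over $e$ by $\tr X^{2(k-1-j)}$. Because $k-j\geq(k+1)/2$, the expectation of~\eqref{second} is at most
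\begin{displaymath}
2^{12}k\eta^{2}\sigma^{2}\sum_{j\leq(k-1)/2}\frac{N\rho_{t}^{2k-2}}{(j+1)^{2}(k-j)^{4}}\leq\frac{2^{17}\sigma^{2}}{\rho_{t}^{2}}\,k\eta^{2}\Phi_{t,k}\leq k\eta^{2}\Phi_{t,k}.
\end{displaymath}

There are at most $(2k)^{i}$ terms of even degree $i\geq4$. By H\"older's inequality for Schatten norms, each is at most $\eta^{i}\tr X^{2k-i}$. Their total expectation is therefore at most
\begin{displaymath}
2(2k\eta/\rho_{t})^{4}(k+1)^{4}\Phi_{t,k}\leq k\eta^{2}\Phi_{t,k},
\end{displaymath}
where we used $k\leq\ell^{2}$, $\eta^{2}=\ell^{-16}$, and $\rho_{t}^{-4}\leq2^{-36}\ell^{2}$. Finally, $(1+2k\eta^{2})\Phi_{t,k}\leq\Phi_{t+1,k}$.
\end{proof}

Moments of order $2q$ are in general far too low to bound the norm. They do show that every active vector is nearly orthogonal to the extreme eigenspace, and randomness does the rest. A similar division between small and large scales occurs in the theory of random lifts~\cite{BL06,MOP20}.

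\begin{theorem}\label{thm:walk}
Algorithm~\ref{alg:walk} returns $\bx\in[-1,1]^{E}$, and the expected number of entries equal to $-1$ is at least $|E|/3$. Let $(\bc_{e})_{e\in E}$ be any fixed subisotropic family with $\|\bc_{e}\|\leq\delta$, which need not be known to the algorithm. Then, w.h.p.,
\begin{equation}\label{walk}
\Big|\sum_{e}x_{e}\big(\ba_{e}^{T}\by+\bc_{e}^{T}\bz\big)^{2}\Big|\leq O(\sigma)\big(\|\by\|^{2}+\|\bz\|^{2}\big)\qquad\forall\,\by,\bz.
\end{equation}
\end{theorem}

\begin{proof}
Since $1/\eta$ is an integer, $\bx$ stays in the cube. We analyze the corrected process in three parts.

\textit{Part}~1: \textit{progress}. By~\eqref{moments} and Markov's inequality, the expected number of indices with a rejected row at a given time is at most
\begin{displaymath}
\sum_{j\geq0}\frac{N}{16\sigma^{2}(j+1)^{2}}\leq\frac{|E|}{8}.
\end{displaymath}
Let $u$ be the expected number of indices that end with $|x_{e}|<1$. At each time, at least $u-|E|/8$ indices are active in expectation. Hence
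\begin{displaymath}
|E|\geq\E\|\bx\|^{2}\geq T\eta^{2}\big(u-|E|/8\big),
\end{displaymath}
so $u\leq|E|/4$. After the last line of the algorithm, the expected number of entries $-1$ is at least $3|E|/8$. For the actual process it is thus at least $|E|/3$.

\textit{Part}~2: \textit{the norm of $X_{T}$}. Fix $t$, put $\Delta=X_{t+1}-X_{t}$, and let $\varPi$ be the spectral projection of $X_{t}$ for the eigenvalues of modulus greater than $2\rho$. By~\eqref{active}, each active index satisfies
\begin{displaymath}
\|\ba_{e}\|\leq32\sigma,\qquad\|\varPi\ba_{e}\|\leq(2\rho)^{-q}\|X_{t}^{q}\ba_{e}\|\leq\delta.
\end{displaymath}
Conditionally on the past and on the active set, \eqref{ser1} and~\eqref{ser3} give, w.h.p.,
\begin{displaymath}
\|\varPi\Delta\varPi\|\leq\eta\sqrt{\Lambda}\,\delta\leq\eta^{2}\rho,\qquad\|\Delta\varPi\|\leq\eta\big(2^{10}\sigma^{2}+4\Lambda\delta\big)^{1/2}\leq\eta\rho.
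\end{displaymath}
Also $\|\Delta\|\leq\eta\leq\rho$. Let $R_{t}=\max\{\|X_{t}\|,4\rho\}$. For a unit vector $\bv$ with $\|(I-\varPi)\bv\|=\zeta$, it follows that
\begin{align*}
|\bv^{T}X_{t+1}\bv|&\leq R_{t}(1-\zeta^{2})+2\rho\zeta^{2}+\eta^{2}\rho+2\eta\rho\zeta+\rho\zeta^{2}\\
&\leq R_{t}+\rho\big(\eta^{2}+2\eta\zeta-\zeta^{2}\big)\leq R_{t}+2\eta^{2}\rho.
\end{align*}
Therefore $\|X_{T}\|\leq4\rho+2T\eta^{2}\rho=20\rho$.

\textit{Part}~3: \textit{the terms containing $\bc_{e}$}. Let $Y_{t}$ be the value of $\sum x_{e}\ba_{e}\bc_{e}^{T}$ at time $t$, and write $Y_{t+1}=Y_{t}+\eta Y$. Summing~\eqref{ser2} over the earlier steps gives $\|Y_{t}^{T}\ba_{e}\|\leq T\sqrt{\Lambda}\,\delta$ for all $e$. The family $(Y_{t}^{T}\ba_{e})$ is subisotropic by~\eqref{trivial}. So~\eqref{ser1} gives $\|Y_{t}^{T}Y\|\leq T\Lambda\delta$, while~\eqref{ser3} gives $\|Y\|\leq\rho$. Thus
\begin{displaymath}
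\|Y_{t+1}\|^{2}\leq\|Y_{t}\|^{2}+2T\Lambda\delta+\eta^{2}\rho^{2},
\end{displaymath}
and $\|Y_{T}\|\leq3\rho$. Finally, summing~\eqref{ser1} over all steps gives $\|\sum x_{e}\bc_{e}\bc_{e}^{T}\|\leq T\sqrt{\Lambda}\,\delta\leq\rho$. Expanding the square in~\eqref{walk} finishes the proof.
\end{proof}

\section{Sparsification of graphs}\label{sec:graph}

Fix a moderate power of two $D\geq2$. A loopless multigraph $\cH$, with $n_{\cH}$ vertices and $m_{\cH}$ edges, is \textit{tame} if its weights are positive integers and its weighted degrees are at most $D$. If $A$ is its Laplacian, its \textit{walk matrix} $I-A/(2D)$ is symmetric, stochastic, and positive semidefinite. A tame graph on $s$ vertices has no eigenvalue in $(0,s^{-2})$, by the Cauchy--Schwarz inequality along paths. We write $\osc_{U}\bv$ for the difference between the largest and smallest values of $\bv$ on $U$.

We first treat tame graphs. The next lemma provides a crude lower bound on the spectrum. It runs Theorem~\ref{thm:SW} on a small sample of a coarse graph. Cuts of the sample need only be accurate relative to the total degree, and uniform sampling achieves this.

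\begin{lemma}\label{lem:gap}
Let $\cH$ be tame with $m_{\cH}\geq\max\{n,n_{\cH}\}$. In expected time $m_{\cH}\ell^{O(1)}$ one can delete at most $m_{\cH}/5$ edges so that, w.h.p., every nonzero Laplacian eigenvalue of the remaining graph is at least $2^{-O(\ell)}$.
\end{lemma}

\begin{proof}
Let $s=2^{20\ell}$ and $s'=(D+1)s$. Components with fewer than $s$ vertices are left alone. Split the others into connected clusters of between $s$ and $s'$ vertices. To do so, repeatedly detach from a spanning tree a lowest subtree with at least $s$ vertices, and attach what remains to a neighboring cluster.

Contracting the clusters gives an unweighted multigraph with $n_{\rm c}\leq n_{\cH}/s$ vertices and $\mu$ nonloop edges. If $\mu\leq m_{\cH}/5$, we delete these edges and are done. Otherwise we sample each of them with probability $p=s^{-1/2}$. In this case $s\leq n_{\cH}$, so $p\mu\geq\sqrt{n}/5$.

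Consider a partition of the clusters that cuts at least $\mu/5$ edges. By Chernoff's bound, it cuts fewer than $p\mu/10$ sampled edges with probability at most $e^{-p\mu/40}$. There are at most $n_{\rm c}^{n_{\rm c}}\leq e^{p\mu/80}$ partitions, so w.h.p.\ this happens for none of them.

Apply Theorem~\ref{thm:SW} to the sample, with $\phi$ a small multiple of $\log^{-3}n$. This takes expected time $O(p\mu\log^{7}n)=O(\mu)$. W.h.p.\ its components form a partition that cuts fewer than $p\mu/10$ sampled edges, and hence fewer than $\mu/5$ edges of $\cH$. Delete the latter edges; if there are too many, start again.

Let $\bv$ have energy at most $1$ on one resulting part. The squared oscillations of $\bv$ on its clusters sum to at most $s'$. Pick one value of $\bv$ from each cluster. The resulting vector has energy at most $3(1+Ds'^{2})$ on the sampled edges of the part. Its squared distance from a constant is therefore at most $6\phi^{-2}(1+Ds'^{2})$. It follows that $\bv$ is within $2^{O(\ell)}$ of a constant on the part.
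\end{proof}

The following lemma is a weak approximation property in which the coarse part has very short rows. The matrix $P$ is needed only in the analysis.

\begin{lemma}\label{lem:WAP}
Let $\cH$ be tame with Laplacian $A$. In expected time $n_{\cH}\ell^{O(1)}$ one can find a subgraph $\cF$ with at least $0.9m_{\cH}-5n_{\cH}$ edges, and a moderate power of two $\kappa$, such that the following holds w.h.p. There is a matrix $P$, with rows of norm at most $16\cdot2^{-\ell^{2}/2}$, for which
\begin{equation}\label{WAP}
\min_{A_{\cF}\bk=\mathbf{0}}\big\|\bv|_{\cF}-\bk-P\bv\big\|^{2}\leq\kappa\|\bv\|_{A}^{2}\qquad\forall\,\bv\in\R^{n_{\cH}}.
\end{equation}
Here $A_{\cF}$ is the Laplacian of $\cF$, and $\bv|_{\cF}$ is the restriction of $\bv$ to the vertices of $\cF$.
\end{lemma}

\begin{proof}
Let $p=2^{-\ell^{2}}$ and $r=2^{11}D^{2}\ell^{4}$. We remove small vertex sets, called \textit{pieces}, in successive passes. At the start of a pass, let $R$ be the set of remaining vertices. Let $A_{R}$ and $W$ be the Laplacian and the walk matrix of the subgraph induced by $R$. Define
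\begin{displaymath}
K:=\frac{1}{r}\sum_{i=0}^{r-1}W^{i},\qquad\psi_{u}(\vartheta):=\sum_{v:\,K_{uv}\leq\vartheta}K_{uv}.
\end{displaymath}

\textit{Step}~1: \textit{classifying the vertices}. Let $\bxi$ have Bernoulli entries with mean $p$. Call $u\in R$ \textit{spread} if the estimate of $\Pr((K\bxi)_{u}>p/4)$ from Lemma~\ref{lem:test}(i) is at least $1/2$.

Suppose $\psi_{u}(p/32)\geq1/2$. The entries $K_{uv}\leq p/32$ then contribute to $(K\bxi)_{u}$ a sum with mean $\mu\geq p/2$ and variance at most $p\mu/32$. By Chebyshev's inequality, the probability in question is at least $3/4$.

Suppose instead $\psi_{u}(8p)\leq1/32$. The support of $\bxi$ meets an entry larger than $8p$ with probability at most $1/8$. The other entries contribute more than $p/4$ with probability at most $1/8$. So the probability in question is at most $1/4$. Hence, w.h.p.,
\begin{equation}\label{spread}
\psi_{u}(8p)>\tfrac{1}{32}\ \text{ if $u$ is spread},\qquad\psi_{u}(p/32)<\tfrac12\ \text{ otherwise}.
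\end{equation}
If at most $n_{\cH}/D$ vertices of $R$ are not spread, we go to Step~4.

\textit{Step}~2: \textit{a local search}. If $u$ is not spread, half of the mass of its row of $K$ lies in at most $2\ell^{2}$ dyadic ranges. So there is a power of two $\theta\in[p/128,1/8]$ such that at least $1/(32\ell^{2}\theta)$ entries of the row exceed $4\theta$. We say that $\theta$ \textit{suits} $u$.

We now use the truncated walks of Spielman and Teng~\cite{ST13}. Let $\bq_{0}=\one_{u}$, and obtain $\bq_{i+1}$ from $W\bq_{i}$ by setting the entries below $\theta/r$ to zero. The mean $\bg$ of $\bq_{0},\ldots,\bq_{r-1}$ satisfies, entrywise,
\begin{displaymath}
K\one_{u}-\theta\one\leq\bg\leq K\one_{u},\qquad A_{R}\,\bg\leq\frac{2D}{r}\sum_{i<r}(\bq_{i}-\bq_{i+1})\leq\frac{2D}{r}\one_{u}.
\end{displaymath}
Each level set $U=\{v:g_{v}>\vartheta\}$ with $\theta\leq\vartheta\leq2\theta$ therefore satisfies
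\begin{equation}\label{size}
U\subset\{v:K_{uv}>\theta\},\qquad\frac{1}{32\ell^{2}\theta}\leq|U|\leq\frac{1}{\theta}.
\end{equation}
Put $h_{v}=\min\{(g_{v}-\theta)_{+},\theta\}$. Then $\bh^{T}A_{R}\bh\leq\bh^{T}A_{R}\,\bg\leq2D\theta/r$, and at most $D/\theta$ edges meet the support of $\bh$. Averaged over $\vartheta$, the number of edges between $U$ and $R\setminus U$ is thus
\begin{displaymath}
\frac{1}{\theta}\sum_{e\subset R}|\bb_{e}^{T}\bh|\leq\frac{D}{\theta}\sqrt{\frac{2}{r}}=\frac{1}{32\ell^{2}\theta}.
\end{displaymath}
So some level set $U$ has at most $|U|$ boundary edges. The search for such a set takes time $\ell^{O(1)}\min\{n_{\cH},1/\theta\}$, whether or not $\theta$ suits $u$.

\textit{Step}~3: \textit{removing pieces}. Let $\beta=1/(2\ell^{2}D)$ and $\gamma=\beta^{2}/32$. For each $\theta$, draw $4\lceil\theta n_{\cH}\rceil/\beta$ uniform vertices of $\cH$ and search from those in $R$. Accept a set $U$ if it satisfies~\eqref{size}, has at most $|U|$ boundary edges, and has at most $|U|/D$ vertices covered by sets accepted earlier in this pass. Its uncovered part becomes a piece. This piece has at least $|U|/2$ vertices and at most $2|U|$ boundary edges. At the end of the pass, the pieces are removed from $R$.

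Some $\theta$ suits at least $\beta n_{\cH}$ vertices. Since $K$ is symmetric and stochastic, each $v$ has $K_{uv}>\theta$ for at most $1/\theta$ vertices $u$. While at most $\gamma n_{\cH}$ vertices are covered, the expected overlap in a trial is therefore at most $\gamma/\theta$. By~\eqref{size} and Markov's inequality, overlap causes rejection with probability at most $32\ell^{2}D\gamma=\beta/2$. So a trial succeeds with probability at least $\beta/2$, and $\lceil\theta n_{\cH}\rceil$ successes cover at least $\gamma n_{\cH}$ vertices.

Given~\eqref{spread}, a pass thus removes $\gamma n_{\cH}$ vertices with probability at least $1/2$. The expected number of passes is $O(1/\gamma)$, which is moderate. At most $4n_{\cH}$ boundary edges are lost in total.

\textit{Step}~4: \textit{the pieces}. A piece $U$ has $2^{O(\ell^{2})}$ vertices and edges. Apply Theorem~\ref{thm:SW} to it with $\phi=\ell^{-7}$, ignoring weights. Let $A_{U}$ and $W_{U}$ be the weighted Laplacian and the walk matrix of the result, and put $r'=4D\ell^{17}$. Apply the norm test with threshold $2^{-\ell^{3}}$ to $\bb_{e}^{T}W_{U}^{r'}$ for every retained edge $e$. Repeat the decomposition until all rows are accepted and at most a tenth of the edges are deleted.

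A correct decomposition has $\|W_{U}^{r'}\bb_{e}\|\leq\sqrt{2}\,e^{-\ell^{3}}$, so the expected number of attempts is bounded. Conversely, acceptance implies w.h.p.\ that
\begin{displaymath}
\tr\big(A_{U}W_{U}^{2r'}\big)=\sum_{e}w_{e}\|W_{U}^{r'}\bb_{e}\|^{2}\leq64D|U|\,2^{-2\ell^{3}}<\tfrac14|U|^{-2}.
\end{displaymath}
An eigenvalue $\lambda\in(0,D/r')$ of $A_{U}$ would contribute at least $\lambda/4\geq|U|^{-2}/4$ to this trace. Hence there is none.

\textit{Step}~5: \textit{the splitting}. Let $\cF$ consist of the decomposed pieces and the subgraph induced by the spread vertices of the final $R$. The other vertices of $R$ meet at most $n_{\cH}$ edges, so $\cF$ has the stated size.

On the pieces, let the rows of $P$ vanish, and let $\bk$ be the mean of $\bv$ on each component. By Step~4, the pieces contribute at most $r'\|\bv\|_{A}^{2}$ to~\eqref{WAP}. For a spread vertex $u$, put $k_{u}=0$. Let $P_{uv}=K_{uv}/\psi_{u}(8p)$ if $v\in R$ and $K_{uv}\leq8p$, and let $P_{uv}=0$ otherwise. By~\eqref{spread}, this row is a probability vector with entries at most $256p$, so its norm is at most $16\sqrt{p}$. Jensen's inequality and $I-K\preceq r(I-W)$ give
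\begin{displaymath}
\sum_{u\text{ spread}}\big(v_{u}-(P\bv)_{u}\big)^{2}\leq32\sum_{u,u'\in R}K_{uu'}(v_{u}-v_{u'})^{2}\leq32r\|\bv\|_{A}^{2}.
\end{displaymath}
Any power of two $\kappa\geq r'+32r$ will do.
\end{proof}

We can now measure the deviation by a smoother and recover a bound in terms of $A$.

\begin{theorem}\label{thm:tame}
Let $\cH$ be tame with Laplacian $A$, and assume $m_{\cH}\geq n$ and $n_{\cH}\leq24\tau m_{\cH}$. In expected time $m_{\cH}\ell^{O(1)}$ one can compute $\bx\in[-1,1]^{m_{\cH}}$ whose expected number of entries $-1$ is at least $m_{\cH}/6$, and for which, w.h.p.,
\begin{equation}\label{tame}
|\bv^{T}A(\bx)\bv|\leq O(\sqrt{\tau})\,\bv^{T}A\bv\qquad\forall\,\bv.
\end{equation}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:gap}, and let $A$ now denote the Laplacian of the remaining graph. This only strengthens~\eqref{tame}. Applying Lemma~\ref{lem:WAP} to that graph gives $\cF$ with at least $0.72m_{\cH}-5n_{\cH}\geq m_{\cH}/2$ edges. Set $x_{e}=0$ outside $\cF$, and define the smoother
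\begin{displaymath}
M:=A_{\cF}+\kappa^{-1}I.
\end{displaymath}
Let $D'$ be the least power of $4$ exceeding $2D$, and put
\begin{displaymath}
Q:=\frac{1}{\sqrt{D'}}\sum_{j<\kappa D'}\binom{2j}{j}4^{-j}\Big(I-\frac{M}{D'}\Big)^{j}.
\end{displaymath}
This is a partial sum of the binomial series for $M^{-1/2}$. The coefficients decrease, so the relative size of the tail is at most $(1-1/(\kappa D'))^{\kappa D'}<1/2$. Hence $\frac12M^{-1/2}\preceq Q\preceq M^{-1/2}$. As $Q$ commutes with $M$, the vectors $\ba_{e}=\sqrt{w_{e}}\,Q\bb_{e}$, $e\in\cF$, are subisotropic.

Run Algorithm~\ref{alg:walk} on these vectors with $\sigma=8\sqrt{\tau}$. Here $X_{t}=QA_{\cF}(\bx)Q$. After moving $\sqrt{w_{e}}$ into the threshold, each tested matrix is applied by moderately many sparse products, with moderately many entries per row and dyadic coefficients of moderate length. So it has a circuit of size $m_{\cH}\ell^{O(1)}$. Lemma~\ref{lem:test} and Theorem~\ref{thm:walk} give the running time and the number of entries $-1$.

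To prove~\eqref{tame}, we may assume $\bv=(A^{+})^{1/2}\bz$ with $\|\bz\|=\|\bv\|_{A}$. Let $\bk$ attain the minimum in~\eqref{WAP}, and let $\br=\bv|_{\cF}-\bk-P\bv$. Split
\begin{displaymath}
\bv|_{\cF}=\bk+\bv_{\rm f}+\bv_{\rm c},\qquad\bv_{\rm c}:=\kappa^{-1}M^{-1}P\bv.
\end{displaymath}
Then $M\bv_{\rm f}=A_{\cF}\bv|_{\cF}+\kappa^{-1}\br$. Taking the inner product with $\bv_{\rm f}$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{stable}
\|\bv_{\rm f}\|_{M}^{2}\leq\|\bv\|_{A}^{2}+\kappa^{-1}\|\br\|^{2}\leq2\|\bz\|^{2},\qquad\text{and hence}\qquad\|\bv_{\rm c}\|_{A_{\cF}}\leq3\|\bz\|.
\end{equation}
Define
\begin{displaymath}
\bc_{e}^{T}:=\tfrac13\sqrt{w_{e}}\,\bb_{e}^{T}\big(\kappa^{-1}M^{-1}\big)P(A^{+})^{1/2}.
\end{displaymath}
This family is fixed before Algorithm~\ref{alg:walk} starts, and it is subisotropic by~\eqref{stable}. The matrix $\kappa^{-1}M^{-1}$ is stochastic, so the rows of $\kappa^{-1}M^{-1}P$ are convex combinations of rows of $P$. Lemmas~\ref{lem:gap} and~\ref{lem:WAP} yield
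\begin{displaymath}
\|\bc_{e}\|\leq16\sqrt{D}\cdot2^{-\ell^{2}/2}\cdot2^{O(\ell)}\leq\delta.
\end{displaymath}
With $\by=Q^{-1}\bv_{\rm f}$, we have $\|\by\|^{2}\leq8\|\bz\|^{2}$ and $\sqrt{w_{e}}\,\bb_{e}^{T}\bv=\ba_{e}^{T}\by+\bc_{e}^{T}(3\bz)$. Now~\eqref{tame} follows from~\eqref{walk}.
\end{proof}

It remains to allow arbitrary weights and degrees. We separate the weights into classes and contract heavier classes first, as is done for spanners in~\cite{MPVX15}.

\begin{lemma}\label{lem:step}
Let a simple weighted graph have $n$ vertices and $m\geq n/\tau$ edges. In expected time $m\ell^{O(1)}$ one can compute a reweighted subgraph with at most $\frac{47}{48}m$ edges which is, w.h.p., an $O(\sqrt{\tau})$-sparsifier.
\end{lemma}

\begin{proof}
Let $d=1/\tau$ and $\Omega=64d^{2}$. Class $j$ consists of the edges with $\Omega^{j}\leq w_{e}<\Omega^{j+1}$. Round their weights down to multiples of $\Omega^{j}/d$, at a relative error of at most $\tau$. Let $A$ be the resulting Laplacian. Select the even or the odd classes, whichever contain at least $m/2$ edges, and put $x_{e}=0$ on the others.

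\textit{Step}~1: \textit{clusters}. Start with singleton clusters, and process the selected classes in decreasing order. At class $j$, consider the clusters joined to another cluster by an edge of this class, and let $n_{j}$ be their number. Cover them by disjoint stars of such edges, each with at least two clusters, and merge each star. This lowers the number of clusters by at least $n_{j}/2$, so $\sum n_{j}\leq2n$.

The star edges form a forest. Give a forest edge $f$ of class $j(f)$ the length $(2/\Omega)^{j(f)}$. Just before class $j$ is processed, each cluster has diameter at most $4(2/\Omega)^{j+2}$. This follows by induction from
\begin{displaymath}
3\cdot4(2/\Omega)^{j+2}+2(2/\Omega)^{j}\leq4(2/\Omega)^{j}.
\end{displaymath}

\textit{Step}~2: \textit{a tame graph}. Fix a depth-first preorder of the final forest. For each class $j$ and each cluster present just before it is processed, list the ends of class-$j$ edges in that cluster in preorder. Cut the list into consecutive \textit{groups} of $d$ ends, the last possibly shorter. Each selected edge now joins two groups. All this takes time $O(m\log\log n)$ by radix sorting and union--find.

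If both ends of an edge lie in one group, put $x_{e}=-1$. The other selected edges, with weights $w_{e}d/\Omega^{j}$, form a tame graph $\cH$ with $D=d^{2}\Omega$. We omit isolated groups. Lists longer than $d$ give at most $4m/d$ groups, and the other lists give at most $\sum n_{j}$ nonisolated ones. So $n_{\cH}\leq6\tau m$.

If $m_{\cH}<m/4$, at least $m/4$ entries are already $-1$, and we put $x_{e}=0$ on $\cH$. Otherwise we apply Theorem~\ref{thm:tame}. With probability at least $1/48$ it gives at least $m/48$ entries $-1$, and we repeat it until it does. Different classes occupy different components of $\cH$, so~\eqref{tame} remains true with the weights $w_{e}$.

\textit{Step}~3: \textit{the error}. Given $\bv\in\R^{n}$, let $\bar{\bv}$ assign to each group the value of $\bv$ at its first end. For a selected edge $e$, let $g_{e}$ and $\bar{g}_{e}$ be $\sqrt{w_{e}}$ times the differences of $\bv$ and $\bar{\bv}$ across $e$.

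In any list, the ends lying below a given forest edge are consecutive. So this forest edge belongs to the subtrees spanned by at most two groups of class $j$. By the Cauchy--Schwarz inequality along paths,
\begin{displaymath}
\sum_{U\text{ of class }j}(\osc_{U}\bv)^{2}\leq8(2/\Omega)^{j+2}\sum_{f:\,j(f)>j}2^{-j(f)}w_{f}(\bb_{f}^{T}\bv)^{2},
\end{displaymath}
where $U$ runs over groups and $f$ over forest edges. Class $j$ contributes at most $2d\Omega^{j+1}$ times this quantity to $\|\bg-\bar{\bg}\|^{2}$. Summing over $j$ gives
\begin{displaymath}
\|\bg-\bar{\bg}\|^{2}\leq\frac{64d}{\Omega}\sum_{f}w_{f}(\bb_{f}^{T}\bv)^{2}\sum_{j<j(f)}2^{j-j(f)}\leq\tau\|\bv\|_{A}^{2}.
\end{displaymath}
Edges inside a group have $\bar{g}_{e}=0$. Hence, by~\eqref{tame},
\begin{displaymath}
|\bv^{T}A(\bx)\bv|\leq\Big|\sum x_{e}\bar{g}_{e}^{2}\Big|+\|\bg-\bar{\bg}\|\,\|\bg+\bar{\bg}\|=O(\sqrt{\tau})\|\bv\|_{A}^{2}.
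\end{displaymath}
The weights $(1+x_{e})w_{e}$ define the required subgraph.
\end{proof}

Iterating this lemma gives our main result.

\begin{theorem}\label{thm:main}
Given a connected simple weighted graph with $n$ vertices and $m$ edges, and $\varepsilon\in(0,1)$, a randomized algorithm returns a reweighted subgraph with $O(n/\varepsilon^{2})$ edges in expected time
\begin{displaymath}
m\big(\varepsilon^{-1}\log\log n\big)^{O(1)}.
\end{displaymath}
W.h.p., this subgraph is an $\varepsilon$-sparsifier.
\end{theorem}

\begin{proof}
Let $\varepsilon'$ be a small constant multiple of $\varepsilon$, and let $m_{i}$ be the number of edges before round $i=1,2,\ldots$ of Algorithm~\ref{alg:outer}. Stop if $m_{i}\leq n/\varepsilon'^{2}$. Otherwise apply Lemma~\ref{lem:step} with $\tau_{i}$ the least power of $4$ such that
\begin{displaymath}
\tau_{i}\geq\max\big\{n/m_{i},\ \varepsilon'^{2}/i^{4}\big\}.
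\end{displaymath}
The numbers $\sqrt{n/m_{i}}$ grow geometrically and stay below $\varepsilon'$. Hence $\sum_{i}\sqrt{\tau_{i}}=O(\varepsilon')$, and the accumulated error is at most $\varepsilon$. The expected time is
\begin{displaymath}
\sum_{i\geq1}\big(\tfrac{47}{48}\big)^{i-1}m\big(i\,\varepsilon^{-1}\log\log n\big)^{O(1)}=m\big(\varepsilon^{-1}\log\log n\big)^{O(1)}.\qedhere
\end{displaymath}
\end{proof}

\begin{remark}
Several numbers share a word only in Lemma~\ref{lem:test}. If the random vectors there are processed one at a time, the bound grows by a single factor $\log n$. The dependence on $\varepsilon^{-1}$ is polynomial, so the method of~\cite{JRT24} remains faster once $\varepsilon^{-1}$ exceeds a certain power of $\log n$. We have not tried to reduce the exponents, which are large.
\end{remark}

\section{Setup of multigrid methods}\label{sec:MG}

We now use Theorem~\ref{thm:main} to produce non-Galerkin coarse-grid matrices. The hierarchy follows the sparsified multigrid construction of~\cite{KLPSS16}; what is new is the setup time. As usual for linear solvers, arithmetic on matrix and vector entries is taken to be exact and of unit cost in this section.

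\begin{theorem}\label{thm:MG}
Let $A\in\R^{n\times n}$ be nonsingular, symmetric, and diagonally dominant, with nonpositive off-diagonal entries and $m$ nonzeros. In expected time $m(\log\log n)^{O(1)}$ one can set up a V-cycle whose action is a fixed symmetric matrix $Z$. Applying $Z$ costs $O(n)$ operations and, w.h.p.,
\begin{displaymath}
\tfrac12A^{-1}\preceq Z\preceq2A^{-1}.
\end{displaymath}
\end{theorem}

\begin{proof}
Adding a ground vertex reduces the claim to the pseudoinverse of a connected Laplacian, acting on vectors with zero sum. Let $\varepsilon_{k}=c_{0}/k^{2}$ with a small constant $c_{0}$, and let $A_{1}$ be an $\varepsilon_{1}$-sparsifier of this Laplacian. At level $k$ we have a Laplacian $A_{k}$ with $n_{k}$ vertices. If $n_{k}\leq n^{1/3}$, we factor it directly. Otherwise it has $O(k^{4}n_{k})$ edges, and we proceed as follows, with $\nu=O(\log(k+1))$ sufficiently large.

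\textit{Coarsening}. At least half of the vertices have $O(k^{4})$ neighbors. Mark each of these with probability $1/4$. Call a marked vertex \textit{fine} if at most half of its weighted degree goes to marked vertices, and call all other vertices \textit{coarse}. The expected number of fine vertices is at least $n_{k}/16$. We repeat until there are at least $n_{k}/32$.

Let $A_{\rm ff}$ be the fine block of $A_{k}$ and $D_{\rm f}$ its diagonal. Let $P_{\star}$ be the harmonic extension from the coarse vertices, and let $S=P_{\star}^{T}A_{k}P_{\star}$ be the Schur complement. The Jacobi matrix $J=I-D_{\rm f}^{-1}A_{\rm ff}$ has $A_{\rm ff}$-norm at most $1/2$.

\textit{The coarse-grid matrix}. Expanding $A_{\rm ff}^{-1}$ in its Neumann series writes $S$ as a sum of edges, one for each walk with coarse ends and fine interior. The weight of a walk is the product of its edge weights divided by the weighted degrees of its interior vertices. We keep the walks of length at most $\nu$. They can be listed in time $n_{k}\exp(O(\log^{2}(k+1)))$.

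A random step from a fine vertex leads to a fine vertex with probability at most $1/2$. So the walks of length $r$ that traverse a given edge $e$ in a given position and direction have total weight at most $2^{3-r}w_{e}$. Applying the Cauchy--Schwarz inequality to $P_{\star}\bv$ along each walk, we see that the omitted walks carry energy at most
\begin{displaymath}
\sum_{r>\nu}r^{2}2^{3-r}\|\bv\|_{S}^{2}\leq\varepsilon_{k}\|\bv\|_{S}^{2}.
\end{displaymath}
Merge parallel edges. To keep exponents within a word, discard weights below $n^{-7}w_{\min}$, where $w_{\min}$ is the smallest input weight. Taking Schur complements does not lower the smallest nonzero eigenvalue, which thus stays above a constant multiple of $w_{\min}/n^{2}$. The relative effect of discarding is therefore $O(n^{-4})$. Unless the next level is the last, apply Theorem~\ref{thm:main} with $\varepsilon_{k+1}$. The result $A_{k+1}$ approximates $S$ within a factor $1+O(\varepsilon_{k})$.

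\textit{The cycle}. Let $P$ interpolate each fine value by the weighted mean of its coarse neighbors. By Jensen's inequality and $A_{\rm ff}\preceq2D_{\rm f}$,
\begin{displaymath}
\|(P-P_{\star})\bv\|_{A_{k}}\leq2\|\bv\|_{S}.
\end{displaymath}
The cycle $Z_{k}$ performs $\nu$ Jacobi sweeps on the fine vertices, the correction $PZ_{k+1}P^{T}$, and $\nu$ further sweeps. Let $\widehat{P}$ be $P$ followed by the error propagation of $\nu$ sweeps. The sweeps fix the range of $P_{\star}$, and $(P-P_{\star})\bv$ is supported on the fine vertices. Hence $\|(\widehat{P}-P_{\star})\bv\|_{A_{k}}\leq2^{1-\nu}\|\bv\|_{S}$. For $\bff$ with zero sum and fine part $\bff_{\rm f}$, we have
\begin{align*}
\bff^{T}Z_{k}\bff&=\bff_{\rm f}^{T}(I-J^{2\nu})A_{\rm ff}^{-1}\bff_{\rm f}+\bff^{T}\widehat{P}Z_{k+1}\widehat{P}^{T}\bff,\\
\bff^{T}A_{k}^{+}\bff&=\bff_{\rm f}^{T}A_{\rm ff}^{-1}\bff_{\rm f}+\bff^{T}P_{\star}S^{+}P_{\star}^{T}\bff.
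\end{align*}
With $S^{+}$ in place of $Z_{k+1}$, these agree within a factor $1+O(2^{-\nu})$. All terms are nonnegative. So if $Z_{k+1}$ approximates $A_{k+1}^{+}$ within a factor $e^{\alpha}$, then $Z_{k}$ approximates $A_{k}^{+}$ within $e^{\alpha+O(\varepsilon_{k})}$. Since $\sum\varepsilon_{k}=O(c_{0})$, the spectral bounds follow.

Finally, $n_{k}\leq(31/32)^{k-1}(n+1)$. One cycle therefore costs $\sum_{k}O(\nu k^{4}n_{k})=O(n)$. After the first sparsification, the expected setup time is
\begin{displaymath}
O(n)+\sum_{k}n_{k}\exp\big(O(\log^{2}(k+1))\big)(\log\log n)^{O(1)}=n(\log\log n)^{O(1)}.
\end{displaymath}
Every sparsified graph has more than $n^{1/3}$ vertices, so all calls succeed w.h.p.
\end{proof}

\section{Conclusions}\label{sec:con}

We have shown that, for fixed accuracy, spectral sparsifiers of optimal size can be computed within a factor $(\log\log n)^{O(1)}$ of linear time. The algorithm measures the deviation by a smoother, through moments of low order, and a two-grid splitting gives the multiplicative bound. The same time suffices to set up a multigrid preconditioner with linear cost and bounded condition number. Whether either task can be done in $O(m)$ time remains open, as does the removal of the polynomial dependence on $\varepsilon^{-1}$.

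\end{document}
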